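\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\widetilde{\mathcal G}}
\newcommand{\bt}{\beta_{\mathrm{tot}}}
\newcommand{\pss}{\mathit{PSS}}
\newcommand{\ssp}{\mathit{SSP}}
\newcommand{\qst}{\mathit{QSt}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Baumslag--Solitar relations and Hamiltonian maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

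\begin{abstract}
Let $(M,\omega)$ be a closed symplectic manifold. We prove the following.

1. If a nontrivial Hamiltonian diffeomorphism is conjugate in $\Symp_0(M,\omega)$ to its $k$-th power, with $|k|\ge2$, then $M$ is geometrically uniruled. This settles the embedding problem for solvable Baumslag--Solitar groups on all non-uniruled manifolds. Polterovich treated the case $\pi_2(M)=0$ in 2002.

2. If $M$ is not geometrically uniruled, then Higman's group and the finite index subgroups of $SL_2(\Z[1/m])$, $m\ge 2$, have no nontrivial Hamiltonian action on $M$, whatever its dimension.

3. On any $M$, the total bar-length of a smooth Hamiltonian diffeomorphism is finite, with no assumption on its fixed points.

The main step is an automatic continuity theorem for roots of Hamiltonian maps. It comes from a reverse triangle inequality in $\Z/p$-equivariant Floer theory.
\end{abstract}

\maketitle
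\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
The symplectic side of the Zimmer program asks which discrete groups act by Hamiltonian diffeomorphisms on closed symplectic manifolds. A basic test case is the solvable Baumslag--Solitar group $BS(1,k)$, defined by the single relation
\begin{equation}\label{eq:BS}
\psi\phi\psi^{-1}=\phi^k,\qquad |k|\ge 2 .
\end{equation}
The corresponding relation for flows is easily excluded. If $\psi$ rescales the flow of an autonomous Hamiltonian $H$ by $k$, then $H\circ\psi^{-1}-kH$ is constant, and hence so is $H$. For a single diffeomorphism there is no function to rescale. Preservation of volume is no obstruction either, because the geodesic and horocycle flows of a closed hyperbolic surface contain elements satisfying \eqref{eq:BS}.

Polterovich replaced $H$ by the action spectrum. He proved that \eqref{eq:BS} forces $\phi=\id$ in $\Ham(M,\omega)$ when $\pi_2(M)=0$ \cite[Proposition 1.6.H]{Pol}. Related results on distortion are due to Gal--K\c{e}dra \cite{GK} in the aspherical setting and to Franks--Handel \cite{FH} for surfaces. Polterovich's argument needs a bounded action spectrum, and so it breaks down as soon as $\omega$ is nonzero on $\pi_2(M)$. To our knowledge the question has remained open for such manifolds in dimension at least four, even for a $K3$ surface or a blown-up torus.

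The analogous question for finite groups has been answered. Hamiltonian torsion was excluded for $\pi_2(M)=0$ in \cite{Pol} and for Calabi--Yau and negative monotone manifolds by Atallah--Shelukhin \cite{AS}. Bai--Shelukhin--Wilkins--Xu \cite{BSWX} excluded it on all non-uniruled manifolds. In this paper we reach the same generality for the torsion-free groups $BS(1,k)$.

\subsection{Main results}
Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n>0$, and all diffeomorphisms are $C^\infty$. We write $\pi:\G\to\Ham(M,\omega)$ for the universal cover. The identity component $\Symp_0(M,\omega)$ of the symplectomorphism group acts on $\G$ by conjugation.

\subsubsection{Maps conjugate to their own powers}

\begin{defn}
We call $(M,\omega)$ \textbf{geometrically uniruled} if each point of $M$ lies on a nonconstant $J$-holomorphic sphere, for each $\omega$-compatible $J$. Otherwise we call it \textbf{non-uniruled}.
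\end{defn}

Non-uniruled manifolds include all symplectically aspherical manifolds and all compact K\"ahler manifolds of nonnegative Kodaira dimension, with any K\"ahler form. By \cite{McD92} they also include all symplectic four-manifolds which are not rational or ruled.

\begin{thm}[Conjugacy to a power $\Rightarrow$ uniruledness]\label{thm:main}
Let $(M,\omega)$ be non-uniruled, and let $\phi,\psi\in\Symp_0(M,\omega)$ satisfy \eqref{eq:BS}. Then $\phi^{k-1}=\id$. If $\phi$ is Hamiltonian, then $\phi=\id$.
\end{thm}

Thus every homomorphism $BS(1,k)\to\Symp_0(M,\omega)$ has abelian image. The exponent $k-1$ is optimal: take $\psi=\id$ and a translation of a torus of order $|k-1|$. Nothing is assumed about the fixed points of $\phi$, the periods of $\omega$, or the first Chern class.

\begin{cor}[Groups with no Hamiltonian actions]\label{cor:groups}
Let $(M,\omega)$ be non-uniruled.
\begin{enumerate}
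\item Let $\Gamma$ have finite index in $SL_d(\Z[1/m])$, with $d,m\ge2$. Every homomorphism $\Gamma\to\Symp_0(M,\omega)$ has finite image, and every homomorphism $\Gamma\to\Ham(M,\omega)$ is trivial.
\item Every homomorphism to $\Symp_0(M,\omega)$ from Higman's group
\[
\langle\, a_i,\ i\in\Z/4 \mid a_ia_{i+1}a_i^{-1}=a_{i+1}^2\,\rangle
\]
is trivial.
\end{enumerate}
\end{cor}

\begin{remark}
The theorems on Zimmer's conjecture in \cite{BFH}, and in \cite{GC} for $S$-arithmetic groups, require the manifold to have small dimension compared with the group. Corollary \ref{cor:groups} has no such restriction. It also covers $d=2$, where $\Gamma$ does not have property (T).
\end{remark}

\subsubsection{Total bar-length and roots}
Fix a prime $p$. For $g\in\G$, let $\beta_1(g)\ge\beta_2(g)\ge\cdots$ be the lengths of the finite bars in its Floer barcode over $\F_p$, followed by zeros if there are finitely many. Put $\bt(g)=\sum_j\beta_j(g)$. When $g$ is degenerate, infinitely many terms may be nonzero.

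\begin{thm}[Finiteness of the total bar-length]\label{thm:finite}
On any closed symplectic manifold, $\bt(g)<\infty$ for all $g\in\G$. Moreover $\bt$ is continuous for the $C^\infty$-topology on Hamiltonians, and
\begin{equation}\label{eq:smith}
\bt(g^p)\ge p\,\bt(g)\qquad\text{for all } g\in\G .
\end{equation}
\end{thm}

In the nondegenerate case, \eqref{eq:smith} is Shelukhin's Smith-type inequality \cite{She22}, in the generality of \cite{BSWX}. \c{C}ineli--Ginzburg--G\"urel \cite{CGG2} bound the number of bars longer than $\epsilon$ by a power of $1/\epsilon$, but that power is too large to give summability.

\begin{thm}[Automatic continuity]\label{thm:cont}
Let $(M,\omega)$ be non-uniruled. For each prime $p$ there is a pseudo-norm $\gamma_p$ on $\G$, invariant under $\Symp_0(M,\omega)$, with the following properties.
\begin{enumerate}
\item If $\gamma_p(g)=0$, then $\pi(g)=\id$.
\item For all $g\in\G$ and $s\ge1$,
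\[
p^s\gamma_p(g)\le\gamma_p(g^{p^s})+2s\big(\bt(g^{p^s})+\bt(g^{-p^s})\big).
\]
\item Let $A\subset\Q$ be a subgroup with $pA=A$, and let $\rho:A\to\G$ be any homomorphism. Then $\gamma_p\circ\rho$ extends to a continuous function on $\R$.
\end{enumerate}
\end{thm}

The closest earlier result concerns aspherical manifolds. There, an inequality of Shelukhin and Wilkins, sharpened in \cite[Section 2]{She24}, bounds $p\gamma(\phi)-\gamma(\phi^p)$ by a sum of bar-lengths of $\phi^p$, where $\gamma$ is the spectral norm. Shelukhin uses it to show that roots of large prime order are small. Part (2) plays the same role for a fixed prime in the presence of holomorphic spheres.

We do not settle the uniruled case of the embedding problem. For uniruled $M$ our method gives only the following restriction.

\begin{cor}\label{cor:general}
Let $(M,\omega)$ be any closed symplectic manifold. Suppose that $\phi\in\Ham(M,\omega)$ and $\psi\in\Symp_0(M,\omega)$ satisfy \eqref{eq:BS}, with $k$ a power of $p$. Then no iterate of $\phi$ has a finite bar over $\F_p$.
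\end{cor}

\subsection{Methods}
Relation \eqref{eq:BS} provides roots of $\phi$ of arbitrarily high order, all conjugate to $\phi$. We show that such roots tend to the identity in a conjugation invariant pseudo-norm.

The main tool is the equivariant pair-of-pants product of Seidel \cite{Sei} and Shelukhin--Zhao \cite{SZ}, which multiplies the action filtration by $p$. On general closed manifolds it was constructed by Bai--Xu \cite{BX26}, and we use it in the form given in \cite{BSWX}. The idea of reading uniruledness from quantum Steenrod powers is taken from \cite{AS,BSWX} and the works cited there.

Three further ingredients are needed. First, on a non-uniruled manifold the coefficient of the unit is a ring homomorphism on Floer cohomology; for rational quantum homology this observation is McDuff's \cite{McD09}. We define $\gamma_p$ from the norm of this homomorphism. Second, Cramer's rule extends any Floer cocycle of $g^p$ to an equivariant cocycle, at a cost in action of at most $2\bt(g^p)$. This reverses the triangle inequality. Third, we show that this cost is finite by combining the tomographs of \cite{CGG1} with Yomdin's polynomial approximation \cite{Yom}. Polynomial approximation was applied to barcodes of functions in \cite{BP}.

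\subsection{Outline of the paper}
Section \ref{sec:prelim} states the Floer-theoretic results that we use. Section \ref{sec:total} proves Theorem \ref{thm:finite}. Section \ref{sec:proofs} proves the other main results, assuming one proposition on holomorphic spheres, which is established in Section \ref{sec:aug}. Appendix \ref{app} contains a volume estimate for smooth maps.

\section{Preliminaries}\label{sec:prelim}

For a commutative ring $R$, let $\Lambda_R$ be the ring of series $\sum a_iq^{\lambda_i}$ with $a_i\in R$ and real exponents $\lambda_i\to+\infty$. The valuation $\nu$ is the least exponent that occurs, and $\Lambda_{0,R}=\{\nu\ge0\}$. We abbreviate $\Lambda=\Lambda_{\F_p}$ and $\Lambda_0=\Lambda_{0,\F_p}$. Let $\Pi=\omega(\pi_2(M))$, a countable subgroup of $\R$.

\subsection{Floer theory}
Hamiltonians are $1$-periodic in time and have mean zero at each time. For $g\in\G$, let $\|g\|$ be the infimum of $\int_0^1\max|H_t|\,dt$ over all $H$ generating $g$. We use cohomological conventions, so the differential increases the action $\mathcal A_H$.

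Let $H$ be nondegenerate. Its action spectrum $\Spec(H)$ is a finite union of cosets of $\Pi$. Let $C(H)$ be the Floer complex over $\Lambda_0$, with one basis element $q^{-\mathcal A_H(\bar x)}\bar x$ for each contractible $1$-periodic orbit $x$, capped arbitrarily. Continuation maps identify $H(C(H))\otimes\Lambda$ with a vector space $HF$ which does not depend on $H$. This space carries the pair-of-pants product $*$. There are maps
\[
\pss:H^*(M;\Lambda)\to HF,\qquad \ssp:HF\to H^*(M;\Lambda),
\]
and $\pss$ is an isomorphism \cite[Theorems A--C, E, F]{BX26}. We do not assume that these maps are mutually inverse.

Let $L(H)\subset HF$ be the image of $H(C(H))$. It is the lattice of classes with nonnegative spectral invariant. The bar-lengths are defined by
\begin{equation}\label{eq:bars}
H(C(H))\cong L(H)\oplus\bigoplus_j\Lambda_0/q^{\beta_j(H)}\Lambda_0 .
\end{equation}
In this notation, the standard properties of spectral invariants and barcodes read as follows.

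\begin{thm}[{\cite[Theorems K, L]{BX26}, \cite{UZ}; see \cite[Section 2.1]{BSWX}}]\label{thm:floer}
The lattice $L(H)$ depends only on the element $g\in\G$ generated by $H$, and the bar-lengths depend only on $\pi(g)$. For nondegenerate elements the following hold.
\begin{enumerate}
\item If $\|g^{-1}h\|<\delta$, then $q^\delta L(g)\subset L(h)$ and $|\beta_j(g)-\beta_j(h)|\le2\delta$ for all $j$.
\item $L(g)*L(h)\subset L(gh)$.
\item $L(H)$ has a basis of elements $q^{-s_i}\pss(u_i)$, where $s_i\in\Spec(H)$ and all exponents of $q$ in $u_i$ lie in $\Pi$. Each $\beta_j(H)$ is a difference of two elements of $\Spec(H)$.
\end{enumerate}
\end{thm}

By (1), each $\beta_j$ extends to a Lipschitz function on $\G$. This function is invariant under $\Symp_0(M,\omega)$. Indeed, let $H$ be nondegenerate and let $\psi_s$ be a symplectic isotopy starting at the identity. The Hamiltonians $H\circ\psi_s^{-1}$ all have the same spectrum. So $s\mapsto\beta_j(H\circ\psi_s^{-1})$ is continuous and takes values in a countable set, and is therefore constant. The degenerate case follows by density.

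\subsection{Equivariant Floer cohomology}
Put $K_0=\F_p[\![t]\!]$ and $K=\F_p(\!(t)\!)$. Then $H^*(B\Z/p;\F_p)$, completed, is $K_0\oplus K_0\theta$. Here $\theta^2=0$ if $p$ is odd and $\theta^2=t$ if $p=2$. Let $\qst_p$ be the quantum Steenrod power \cite[Theorem H]{BX26}. If $H$ generates $g$, then $H^{(p)}_\tau=pH_{p\tau}$ generates $g^p$.

\begin{thm}[{\cite[Theorems I, J, M]{BX26}, \cite[Lemma 2.8, Theorems 2.12, 2.13, 2.17--2.19]{BSWX}}]\label{thm:eq}
Suppose that $H$ and $H^{(p)}$ are nondegenerate, and write $(C,d)=C(H^{(p)})$.
\begin{enumerate}
\item The equivariant Floer complex is $D=(C\oplus C\theta)\otimes_{\Lambda_0}\Lambda_{0,K_0}$. Its differential $\partial$ is $\Lambda_{0,K_0}$-linear, and for some operator $S$,
\[
\partial|_{t=0}=\begin{pmatrix}d&0\\ S&\pm d\end{pmatrix}.
\]
\item There is a $\Lambda_{0,K_0}$-linear map
\[
\ssp_{\Z/p}:H(D)\to H^*(M;\Lambda_{K_0})\oplus H^*(M;\Lambda_{K_0})\theta
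\]
which is an isomorphism over $\Lambda_K$. Modulo $(t,\theta)$ it reduces to $\ssp$.
\item The equivariant $p$-th power $P:H(C(H))\to H(D\otimes\Lambda_{0,K})$ satisfies
\[
\ssp_{\Z/p}(P(y))=\qst_p(\pss^{-1}y),\qquad
\ssp_{\Z/p}(\theta P(y))=\theta\,\qst_p(\pss^{-1}y).
\]
The classes $P(y)$ and $\theta P(y)$ generate $H(D\otimes\Lambda_{0,K})$ over $\Lambda_{0,K}$.
\end{enumerate}
\end{thm}

\begin{remark}
Two points in this formulation are features of the construction rather than parts of the cited statements. The equivariant moduli spaces couple the ordinary ones with gradient lines in $S^\infty$. The terms of order zero in $(t,\theta)$ come from constant lines, which gives the reduction in (2); compare Claim A in the proof of \cite[Proposition 4.6]{BSWX}.

Next, each equivariant complex is the invariant part $X^{\Z/p}$ of a complex $X$ of free $\F_p[\Z/p]$-modules, and each map is the restriction of an equivariant one. Let $V$ be the extension of $\F_p$ by $\F_p$ classified by $\theta$. Then $\theta$ acts as the connecting map of
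\[
0\to X^{\Z/p}\to(X\otimes V)^{\Z/p}\to X^{\Z/p}\to0 .
\]
This sequence is natural in $X$, so all the maps commute with $\theta$ on cohomology, as used in (3).
\end{remark}

We also use two results of Bai--Shelukhin--Wilkins--Xu.

\begin{thm}[{\cite[Theorem 2.20]{BSWX}}]\label{thm:smith}
If $H$ and $H^{(p)}$ are nondegenerate, then $\bt(H^{(p)})\ge p\,\bt(H)$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.3]{BSWX}}]\label{thm:torsion}
If $(M,\omega)$ is non-uniruled, then $\Ham(M,\omega)$ is torsion-free.
\end{thm}

\section{Total bar-length for degenerate Hamiltonians}\label{sec:total}

In this section $(M,\omega)$ is arbitrary. Let $b_\epsilon(g)$ be the number of $j$ with $\beta_j(g)>\epsilon$. On Euclidean spaces we use the maximum norm.

\begin{lemma}\label{lem:volume}
Let $r\ge1$, and let $F:[0,1]^d\to\R^d$ be a $C^r$ map whose partial derivatives of order $r$ are bounded by $B\ge1$. Then for $0<\epsilon\le1$,
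\[
\int_{\{|F|\le\epsilon\}}|\det DF|\le C(d,r)\,\epsilon^d\,(B/\epsilon)^{d/r}.
\]
\end{lemma}

\begin{proof}
See Appendix \ref{app}.
\end{proof}

\begin{prop}\label{prop:count}
Let $r\ge1$, and let $\mathcal B\subset\Ham(M,\omega)$ be bounded in the $C^r$ norm. There are constants $\kappa,\epsilon_0>0$ such that
\[
b_\epsilon(g)\le \kappa\,\epsilon^{-2n/r}\qquad\text{whenever } \pi(g)\in\mathcal B \text{ and } 0<\epsilon\le\epsilon_0 .
\]
\end{prop}

\begin{proof}
Choose functions $h_1,\dots,h_N$ of mean zero whose Hamiltonian vector fields span $TM$ at every point. For $v\in\R^N$, let $\tilde f_v\in\G$ be generated by $\sum v_ih_i$, and put $f_v=\pi(\tilde f_v)$. Then $\|\tilde f_v\|\le C_0|v|$.

Fix $x_*\in M$. Choose $2n$ of the vector fields which form a basis at $x_*$, and split $v=(u,w)\in\R^{2n}\times\R^{N-2n}$ accordingly. The map
\[
(x,u,w)\mapsto(x,f_{(u,w)}(x),w)
\]
is a local diffeomorphism at $(x_*,0,0)$. Multiply the $u$-component of its local inverse by a cutoff function equal to $1$ near $(x_*,x_*,0)$. We obtain a smooth map $\Psi:M\times M\times\R^{N-2n}\to\R^{2n}$, a closed coordinate cube $Q$ around $x_*$, and $\delta\in(0,1]$, such that
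\[
\Psi(x,f_{(u,w)}(x),w)=u\qquad\text{for } x\in Q \text{ and } |u|,|w|\le\delta .
\]
Cover $M$ by finitely many such cubes, and take $\delta$ to be common to all of them.

Let $\phi=\pi(g)\in\mathcal B$ and $\epsilon\le\delta$. On each cube put $F_w(x)=\Psi(x,\phi(x),w)$. These maps are uniformly bounded in $C^r$. If $|v|\le\epsilon$, then every fixed point $x\in Q$ of $f_v^{-1}\phi$ satisfies $F_w(x)=u$. The area formula and Lemma \ref{lem:volume} give
\[
\int_{|u|\le\epsilon}\#F_w^{-1}(u)\,du=\int_{\{|F_w|\le\epsilon\}}|\det DF_w|\le C_1\,\epsilon^{2n-2n/r}.
\]
Integrate over $|w|\le\epsilon$ and sum over the cubes. The average of $\#\mathrm{Fix}(f_v^{-1}\phi)$ over $|v|\le\epsilon$ is then at most $C_2\epsilon^{-2n/r}$.

For small $\delta$, the map $(x,v)\mapsto(\phi(x),f_v(x))$ is transverse to the diagonal. By Sard's theorem, $f_v^{-1}\phi$ is nondegenerate for almost every $v$. We can therefore choose $|v|\le\epsilon$ so that $f_v^{-1}\phi$ is nondegenerate and has at most $C_2\epsilon^{-2n/r}$ fixed points. The same holds for its conjugate $\phi f_v^{-1}$.

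Hence $\beta_j(g\tilde f_v^{-1})=0$ for $j>C_2\epsilon^{-2n/r}$. Theorem \ref{thm:floer}(1) gives $\beta_j(g)\le2C_0\epsilon$ for these $j$. Thus $b_{2C_0\epsilon}(g)\le C_2\epsilon^{-2n/r}$, and the claim follows on rescaling $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Apply Proposition \ref{prop:count} with $r=4n$. If $\epsilon\le\epsilon_0$ and $\beta_j(g)>\epsilon$, then $j\le \kappa\epsilon^{-1/2}$. It follows that
\[
\beta_j(g)\le (\kappa/j)^2\qquad\text{whenever } (\kappa/j)^2<\epsilon_0 .
\]
So $\sum_j\beta_j(g)$ converges, with tails that are uniform on $C^{4n}$-bounded sets of diffeomorphisms. Each term is continuous. Hence $\bt$ is finite and $C^\infty$-continuous.

Every $H$ is a $C^\infty$-limit of Hamiltonians $H_i$ such that $H_i$ and $H_i^{(p)}$ are nondegenerate. Thus \eqref{eq:smith} follows from Theorem \ref{thm:smith} by passing to the limit.
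\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:general}]
For every $j$, the map $\phi^j$ is conjugate to $\phi^{jk}$. Iterating \eqref{eq:smith} gives
\[
\bt(\phi^j)=\bt(\phi^{jk})\ge k\,\bt(\phi^j).
\]
Since $\bt(\phi^j)$ is finite, it vanishes.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

From now on $(M,\omega)$ is non-uniruled.

\subsection{The reverse triangle inequality}
For a cohomology class $u$ of $M$ with any coefficients, let $\chi_0(u)$ be the coefficient of $1\in H^0(M)$ in $u$. We call
\[
\chi=\chi_0\circ\pss^{-1}:HF\to\Lambda
\]
the \textbf{augmentation}. The following proposition is proved in Section \ref{sec:aug}.

\begin{prop}\label{prop:aug}
For all $y,y'\in HF$ and $u\in H^*(M;\Lambda)$,
\[
\chi_0(\ssp(y))=\chi(y),\qquad \chi(y*y')=\chi(y)\chi(y'),\qquad \chi_0(\qst_p(u))=\chi_0(u)^p .
\]
\end{prop}

For nondegenerate $g\in\G$, define $c(g)\in\R$ by
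\[
\chi(L(g))=q^{-c(g)}\Lambda_0 .
\]
By Theorem \ref{thm:floer}(1), $c$ extends to a Lipschitz function on $\G$. By Theorem \ref{thm:floer}(3),
\begin{equation}\label{eq:spec}
c(H)\in\Spec(H)\qquad\text{for nondegenerate } H .
\end{equation}
As for the bar-lengths, these two facts imply that $c$ is invariant under $\Symp_0(M,\omega)$. Theorem \ref{thm:floer}(2) and the multiplicativity of $\chi$ give
\begin{equation}\label{eq:super}
c(gh)\ge c(g)+c(h),
\end{equation}
first for nondegenerate elements and then by continuity for all. In particular $c(g^p)\ge p\,c(g)$. Our key lemma bounds the defect.

\begin{lemma}[Reverse triangle inequality]\label{lem:key}
For every $g\in\G$,
\[
c(g^p)\le p\,c(g)+2\bt(g^p).
\]
\end{lemma}

\begin{proof}
Both sides are continuous, by Theorem \ref{thm:finite}. So we may assume that $g$ is generated by a Hamiltonian $H$ with $H$ and $H^{(p)}$ nondegenerate. We use the notation of Theorem \ref{thm:eq}. For a cocycle $z$ of $D\otimes\Lambda_{0,K}$, let $\widehat\chi(z)\in\Lambda_K$ be the coefficient of $\theta^0$ in $\chi_0(\ssp_{\Z/p}[z])$. If $z\in D$, then $\widehat\chi(z)\in\Lambda_{K_0}$.

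\smallskip
\noindent\emph{Step 1: a lower bound for all equivariant cocycles.}
Let $y\in H(C(H))$. Theorem \ref{thm:eq}(3) and Proposition \ref{prop:aug} give
\[
\widehat\chi(P(y))=\chi(y)^p,\qquad\widehat\chi(\theta P(y))=0 .
\]
We have $\nu(\chi(y))\ge-c(g)$, and these classes generate the cohomology over $\Lambda_{0,K}$. Therefore
\begin{equation}\label{eq:lower}
\nu(\widehat\chi(z))\ge-p\,c(g)\qquad\text{for every cocycle } z\in D .
\end{equation}

\smallskip
\noindent\emph{Step 2: a maximal minor of $\partial$.}
Let $e_1,\dots,e_N$ be the basis of $C$, and let $\ell$ be the rank of $d$ over $\Lambda$. Then $\dim HF=N-2\ell$. By Theorem \ref{thm:eq}(2), the cohomology of $D\otimes\Lambda_K$ has dimension $2(N-2\ell)$. Since $D$ has rank $2N$, the rank of $\partial$ over the field $\Lambda_K$ is $2\ell$.

The module $C/\ker d$ is free, so $\operatorname{coker}d$ and $H(C)$ have the same torsion. By \eqref{eq:bars} and the Smith normal form, the $\ell\times\ell$ minors of $d$ generate the ideal $q^{\bt(g^p)}\Lambda_0$. Choose a set $I$ of $\ell$ rows and a set $J$ of $\ell$ columns such that $\delta=\det d_{IJ}$ has
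\[
\nu(\delta)=\bt(g^p).
\]
If $\ell=0$, take $\delta=1$. Let $B$ be the submatrix of $\partial$ with rows $I'=I\sqcup I\theta$ and columns $J'=J\sqcup J\theta$. Put $\Delta=\det B\in\Lambda_{0,K_0}$. Theorem \ref{thm:eq}(1) gives $\Delta|_{t=0}=\pm\delta^2\ne0$. So the $2\ell$ rows in $I'$ span the row space of $\partial$ over $\Lambda_K$.

\smallskip
\noindent\emph{Step 3: extending a cocycle.}
Choose a cocycle $x\in C$ with $\nu(\chi[x])=-c(g^p)$, and regard it as an element of $D$. Let $w\in D$ be supported on $J'$, with coordinates $\operatorname{adj}(B)\,(\partial x)_{I'}$. Set
\[
z=\Delta x-w\in D .
\]
Then
\[
(\partial z)_{I'}=\Delta\,(\partial x)_{I'}-B\operatorname{adj}(B)\,(\partial x)_{I'}=0 .
\]
Since these rows span the row space, $\partial z=0$.

Write $w|_{t=0}=w_0+w_1\theta$. At $t=0$, the rows $I$ of the identity $Bw=\Delta\,(\partial x)_{I'}$ read
\[
d_{IJ}\,w_0=\pm\delta^2(dx)_I=0 .
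\]
Hence $w_0=0$, and $z\equiv\pm\delta^2x$ modulo $(t,\theta)$. Theorem \ref{thm:eq}(2) and Proposition \ref{prop:aug} now give $\widehat\chi(z)|_{t=0}=\pm\delta^2\chi[x]$. Setting $t=0$ cannot decrease the valuation, so
\[
\nu(\widehat\chi(z))\le2\bt(g^p)-c(g^p).
\]
Together with \eqref{eq:lower}, this proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cont}}
Let $e$ be the unit of $\G$. By \eqref{eq:super}, $c(e)\le0$. Theorem \ref{thm:finite} gives $\bt(e)=0$, and then Lemma \ref{lem:key} gives $c(e)\ge0$. So $c(e)=0$. Define
\[
\gamma_p(g)=-c(g)-c(g^{-1}).
\]
This function is symmetric and $\Symp_0(M,\omega)$-invariant, and it vanishes at $e$. By \eqref{eq:super} it is nonnegative and subadditive.

\begin{proof}[Proof of (1)]
The set $\mathcal N=\{\gamma_p=0\}$ is a normal subgroup of $\G$. Suppose that $\pi(\mathcal N)\ne\{\id\}$. By Banyaga's theorem \cite{Ban}, $\Ham(M,\omega)$ is simple and $\G$ is perfect. Simplicity gives $\G=\mathcal N\cdot\ker\pi$. Since $\ker\pi$ is central, $\G=[\G,\G]\subset\mathcal N$.

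Thus $c(g^{-1})=-c(g)$ for all $g$. Applying \eqref{eq:super} to $gh$ and to its inverse shows that $c$ is a homomorphism. It vanishes because $\G$ is perfect.

Now take a Morse function $F$ of mean zero for which $0$ is not a critical value. For small $\delta>0$, the Hamiltonian $\delta F$ is nondegenerate and its only $1$-periodic orbits are the critical points. By \eqref{eq:spec}, for every such $\delta$ some critical point $x$ satisfies $\delta F(x)\in\Pi$. Only countably many $\delta$ have this property, a contradiction.
\end{proof}

\begin{proof}[Proof of (2)]
Put $b(g)=\bt(g)+\bt(g^{-1})$. Apply Lemma \ref{lem:key} and \eqref{eq:smith} to $g$ and to $g^{-1}$. We get
\[
p\,\gamma_p(g)\le\gamma_p(g^p)+2b(g^p),\qquad p\,b(g)\le b(g^p).
\]
Therefore, for $0\le i<s$,
\[
p^{s-i}\gamma_p(g^{p^i})-p^{s-i-1}\gamma_p(g^{p^{i+1}})\le2p^{s-i-1}\,b(g^{p^{i+1}})\le2b(g^{p^s}).
\]
Summing over $i$ gives the claim.
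\end{proof}

\begin{proof}[Proof of (3)]
We may assume that $A\ne0$. Write $G=\gamma_p\circ\rho$ and fix a positive $a\in A$. Applying (2) to $\rho(a/p^s)$ gives
\[
G(a/p^s)\le\eta_s:=p^{-s}\big(G(a)+2s\,b(\rho(a))\big).
\]
By Theorem \ref{thm:finite}, $b(\rho(a))$ is finite, so $\sum_s\eta_s<\infty$.

Every $\tau\in a\Z[1/p]$ with $0\le\tau<ap^{-m}$ is a finite sum $\sum_{s>m}d_s\,ap^{-s}$ with digits $0\le d_s<p$. By subadditivity,
\[
G(\tau)\le(p-1)\sum_{s>m}\eta_s ,
\]
and the right side tends to $0$ as $m\to\infty$. Also $|G(\tau)-G(\tau')|\le G(|\tau-\tau'|)$. So $G$ is uniformly continuous on the dense subgroup $a\Z[1/p]$ of $\R$. Its restriction to this subgroup extends to a continuous function $G_a$ on $\R$.

Any two positive elements $a,a'\in A$ are integer multiples of one positive element $a''\in A$. Each of $G_a$ and $G_{a'}$ agrees with $G_{a''}$ on a dense set, so $G_a=G_{a'}$. This common function extends $G$.
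\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:groups}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $\phi$ is Hamiltonian. Let $A=\Z[1/k]$. For $\tau=j/k^r\in A$ put $\phi^\tau=\psi^{-r}\phi^j\psi^r$. By \eqref{eq:BS}, this defines a homomorphism $A\to\Ham(M,\omega)$ with $\psi\phi^\tau\psi^{-1}=\phi^{k\tau}$.

We lift this relation to $\G$. Let $\widetilde A=\pi^{-1}\{\phi^\tau:\tau\in A\}$. Any two elements of $\widetilde A$ project into one cyclic group, and $\ker\pi$ is central. Hence $\widetilde A$ is abelian. It follows that
\[
\sigma(g)=(\psi g\psi^{-1})\,g^{-1}
\]
is an endomorphism of $\widetilde A$ which commutes with conjugation by $\psi$. It is trivial on $\ker\pi=\pi_1\Ham(M,\omega)$, because $\psi$ is symplectically isotopic to the identity. So we may define $\rho(\tau)=\sigma(g)$, where $g$ is any lift of $\phi^\tau$. Then $\rho:A\to\G$ is a homomorphism, and
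\[
\pi(\rho(\tau))=\phi^{(k-1)\tau},\qquad\psi\rho(\tau)\psi^{-1}=\rho(k\tau).
\]

Choose a prime $p$ dividing $k$, so that $pA=A$. By invariance of $\gamma_p$ and Theorem \ref{thm:cont}(3),
\[
\gamma_p(\rho(1))=\gamma_p(\rho(k^{-r}))\longrightarrow\gamma_p(\rho(0))=0\qquad\text{as } r\to\infty .
\]
Theorem \ref{thm:cont}(1) gives $\phi^{k-1}=\id$, and Theorem \ref{thm:torsion} gives $\phi=\id$.

Now let $\phi\in\Symp_0(M,\omega)$. The map $\phi^{k-1}=\psi\phi\psi^{-1}\phi^{-1}$ is a commutator in $\Symp_0(M,\omega)$. It has zero flux, and so it is Hamiltonian. It also satisfies \eqref{eq:BS} with the same $\psi$. By the first case it is the identity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
(1) Since $\Gamma$ has finite index, it contains the elementary matrix $u=E_{12}(N)$ and the matrix $v=\operatorname{diag}(m^j,m^{-j},1,\dots,1)$ for some $N,j\ge1$. They satisfy $vuv^{-1}=u^k$ with $k=m^{2j}$. By Theorem \ref{thm:main}, the kernel of any homomorphism $\Gamma\to\Symp_0(M,\omega)$ contains $u^{k-1}$, which has infinite order.

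The group $\Gamma$ is an irreducible lattice in $SL_d(\R)\times\prod_{p\mid m}SL_d(\Q_p)$, which has total rank at least two. By Margulis' normal subgroup theorem \cite{Mar}, every infinite normal subgroup of $\Gamma$ has finite index. So the image is finite. If the image lies in $\Ham(M,\omega)$, it is trivial by Theorem \ref{thm:torsion}.

(2) Each generator is conjugate to its square. Apply Theorem \ref{thm:main} with $k=2$.
\end{proof}

\section{The augmentation of a non-uniruled manifold}\label{sec:aug}

We prove Proposition \ref{prop:aug}. Here we use the moduli spaces which define the operations. The construction of \cite{BX26} allows any compatible $J$ and achieves transversality by abstract perturbations. In particular, an empty compactified moduli space contributes zero.

Fix $J$ and a point $x_0$ which lies on no nonconstant $J$-holomorphic sphere. Choose a Morse--Smale pair on $M$ whose only local minimum is $x_0$. On Morse cochains, $\chi_0$ is the coefficient of $x_0$.

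For $r\ge1$, an \emph{$r$-configuration} consists of the following data:
\begin{itemize}
\item a $J$-holomorphic map from a sphere with $r+1$ fixed marked points, possibly with bubble trees;
\item $r$ incoming rays and one outgoing ray of the ascending gradient flow, possibly broken, attached at the marked points.
\end{itemize}

\begin{lemma}\label{lem:const}
An $r$-configuration whose outgoing ray ends at $x_0$ is constant. In particular, it has zero energy and all its inputs equal $x_0$.
\end{lemma}

\begin{proof}
An ascending ray which ends at a minimum is constant. So the stable map passes through $x_0$. Its image is connected. If it were nonconstant, one of its nonconstant components would pass through $x_0$, which is excluded. Hence the map is constant. The incoming rays then end at $x_0$, so they are constant too.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:aug}]
By definition, $\qst_p$ counts $p$-configurations coupled with gradient lines in $S^\infty$; see \cite[Section 2.4]{BSWX}. By Lemma \ref{lem:const}, the terms of positive energy do not contribute to the coefficient of $x_0$. The term of zero energy is the classical total Steenrod power \cite[Theorem H]{BX26}. Its component in $H^0(M)$ is $\chi_0(u)^p$. This proves the third identity.

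For the other two identities, consider
\[
\Theta_1(u)=\ssp(\pss\,u),\qquad\Theta_2(u,u')=\ssp(\pss\,u*\pss\,u').
\]
Glue the domains defining $\Theta_r$ along their cylindrical ends. The result is a sphere with $r+1$ marked points and a Hamiltonian connection on the trivial bundle. Scale this connection to zero, keeping $J$ fixed. The parametrized moduli spaces give a chain homotopy from $\Theta_r$ to the count of $r$-configurations. For $r=1$ this is the comparison of $\ssp\circ\pss$ with the pearly map in \cite{BX22}. For $r=2$ it is the gluing cobordism underlying \cite[Theorem J(4)]{BX26}, taken with two inputs and without the parameter in $S^\infty$. In both cases the gluing takes place only along nondegenerate Hamiltonian orbits.

By Lemma \ref{lem:const}, the only $r$-configuration with output $x_0$ is the constant one. It has no automorphisms. It is regular, because a constant sphere is regular and the input constraints are open. So it contributes $1$, and
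\[
\chi_0(\Theta_1(u))=\chi_0(u),\qquad\chi_0(\Theta_2(u,u'))=\chi_0(u)\chi_0(u').
\]
Since $\pss$ is an isomorphism, the first equation says that $\chi_0\circ\ssp=\chi$. The second then says that $\chi$ is multiplicative.
\end{proof}

\appendix

\section{A volume estimate for smooth maps}\label{app}

We prove Lemma \ref{lem:volume} by Yomdin's method \cite{Yom}. All constants depend only on $d$ and $r$.

Put $m=\lceil(B/\epsilon)^{1/r}\rceil$, so that $m\le2(B/\epsilon)^{1/r}$. Divide $[0,1]^d$ into $m^d$ equal cubes. On the cube with lowest corner $x_*$, set
\[
\sigma(y)=\epsilon^{-1}F(x_*+y/m),\qquad y\in[0,1]^d .
\]
The partial derivatives of $\sigma$ of order $r$ are bounded by $B/(\epsilon m^r)\le1$. This cube contributes $\epsilon^d\int_{\{|\sigma|\le1\}}|\det D\sigma|$ to the integral. It therefore suffices to bound $\int_{\{|\sigma|\le1\}}|\det D\sigma|$ by a constant.

Write $\sigma=T+R$, where $T$ is the Taylor polynomial of degree $r-1$ at $0$. Then $R$ and its first derivatives are bounded by a constant $C_1$. On the set $\{|\sigma|\le1\}$ we have $|T|\le1+C_1$. Expanding $d\sigma_i=dT_i+dR_i$ gives
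\[
d\sigma_1\wedge\dots\wedge d\sigma_d=\sum_{|I|+|J|=d}a_{IJ}\,dT_I\wedge dy_J ,
\]
where the functions $a_{IJ}$ are bounded by a constant.

For each $I$ and $J$, the map $\Phi=(T_I,y_J):\R^d\to\R^d$ is polynomial of degree at most $r$. By B\'ezout's theorem, each point has at most $r^d$ preimages at which $\det D\Phi\ne0$. The map $\Phi$ sends $[0,1]^d\cap\{|T|\le1+C_1\}$ into a cube of side $2+2C_1$. By the area formula,
\[
\int_{[0,1]^d\cap\{|T|\le1+C_1\}}|dT_I\wedge dy_J|\le r^d(2+2C_1)^d .
\]
Summing over $I$ and $J$ completes the proof. \qed

\end{document}
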